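\documentclass[10pt, reqno, a4paper]{amsart}

\usepackage{amssymb, amsmath, amsthm, mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dlog}{dlog}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
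\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\tL}{\widetilde{L}}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\bK}{\overline{K}}
\newcommand{\pair}[2]{\langle #1, #2 \rangle}

\title[One birational group for all stable birational classes]
{One Group of Birational Transformations for All Stable Birational Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
	We construct a finitely generated, virtually abelian group $\Gamma$ such that every complex
	variety is stably birational to a variety $X$ with $\Bir(X) \simeq \Gamma$. Hence the group
	$\Bir(X)$ determines no non-constant stable birational invariant of $X$. In particular it does
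	not determine whether $X$ is stably rational, which answers a question of Regeta, Urech and
	van Santen.

	We also describe the bases of all Mori fibre spaces birational to these varieties, and we obtain
	a stably rational Fano variety that is birationally solid.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

All varieties in this article are irreducible and defined over $\CC$. How much of the geometry of a
variety $X$ can be read off from the abstract group $\Bir(X)$ of its birational transformations?
Regeta, Urech and van Santen proved that this group decides whether $X$ is rational and whether $X$
is ruled \cite[Theorems~1.1 and~1.2]{RUS24}. They asked if it also decides stable rationality,
unirationality or rational connectedness. These three properties depend only on the \emph{stable
birational class} of $X$: they do not change when $X$ is replaced by a birational variety or by
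$X \times \PP^1$. Our main result gives a negative answer for all such properties at once:

\begin{theorem}
	\label{thm:main}
	There exist a finitely generated, virtually abelian group $\Gamma$ and integers $m, n > 0$ with
	the following property. For every variety $Z$ of positive dimension there is a variety $X$
	such that
	\[
		X \times \PP^m \ \textrm{is birational to} \ Z \times \PP^{m+n}
		\qquad \textrm{and} \qquad \Bir(X) \simeq \Gamma \, .
	\]
\end{theorem}

\begin{corollary}
	\label{cor:main}
	A stable birational invariant of varieties that depends only on the isomorphism class of the
	group $\Bir(X)$ is constant. Moreover, there are unirational varieties $X$, $Y$ of the same
	dimension with $\Bir(X) \simeq \Bir(Y)$ such that $X$ is stably rational and $Y$ is not.
\end{corollary}

The strongest positive result in this area is due to Chen, Esser, Regeta, Urech and van Santen:
a ruled variety is determined by its group of birational transformations, up to birational
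equivalence and automorphisms of $\CC$ \cite[Theorem~1.2]{CERUS25}. They also showed that
a non-uniruled variety is never determined in this way. The varieties in Theorem~\ref{thm:main}
belong to the remaining class, as they are uniruled and not ruled. They all have the same group,
although $\Bir(X \times \PP^1)$ remembers $X$.

For unirationality and rational connectedness alone, a negative answer follows from classical facts.
A smooth quartic threefold has a finite group of birational transformations and is sometimes
unirational \cite{IM71}, and every finite group is the automorphism group of a curve of genus at
least two. No such shortcut exists for stable rationality. The irrational, stably rational
threefolds of Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{BCSS85} and the
stably rational cubic threefolds of Tschinkel and Zhang \cite{TZ26} are birational to conic bundles,
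so their groups are uncountable. We are not aware of an example in the literature of a stably
rational variety of positive dimension with a countable group of birational transformations.

While $\Gamma$ carries no information about $Z$, the variety $X$ determines $Z$ up to birational
equivalence. This is a consequence of the following rigidity statement:

\begin{theorem}
	\label{thm:rigid}
	The variety $X$ in Theorem~\ref{thm:main} can be chosen together with a dominant rational map
	$\pi \colon X \dashrightarrow Z$ such that the following holds.
	\begin{enumerate}[left=0pt]
		\item Every dominant rational map $X \dashrightarrow S$ whose general fibre is covered by
		rational curves factors through $\pi$.
		\item If $X$ is birational to the total space of a Mori fibre space $W \to S$, then the
		induced map $X \dashrightarrow S$ equals $\pi$ up to a birational map $Z \dashrightarrow S$.
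	\end{enumerate}
\end{theorem}

Recall from \cite{AO18} that a Fano variety is \emph{birationally solid} if it is not birational to a
Mori fibre space over a base of positive dimension. The same proof works when the base is a point,
and it shows that solidity is no obstruction to stable rationality:

\begin{theorem}
	\label{thm:solid}
	There is a stably rational, birationally solid Fano variety $X_0$ of positive dimension, with
	terminal $\QQ$-factorial singularities and Picard rank one, such that $\Bir(X_0)$ is finitely
	generated and virtually abelian.
\end{theorem}

Our examples have very large dimension, and we have made no effort to lower it. The group $\Gamma$
is infinite: up to finite index, it is the unit group of a real cyclotomic field. We do not know
whether a stably rational variety of positive dimension can have a finite group of birational
transformations.

\subsection*{Outline of the proofs and structure of the article}
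The varieties we construct are quotients $X = (T \times B)/G$. Here $G$ is a finite group, $T$ is a
torus whose character lattice $M$ is a $G$-module, and $B \to Z$ is a double cover with ample
canonical class. We compute $\Bir(X)$ by the method of Noether and Fano, in the form that studies
the termination of adjunction \cite{IM71, Co95}. The required notions are collected in
Section~\ref{sec.Prelim}.

The first ingredient is a bound for the order of vanishing of a Laurent polynomial in terms of the
longest segment in its Newton polytope (Section~\ref{sec.Laurent}). The bound does not depend on
the dimension, and it allows coefficients in a function field. Its proof combines the toric
decomposition of Frobenius \cite{Th00} with the argument by which $F$-purity implies log
canonicity \cite{HW02}. Related estimates for Seshadri constants are due to Ambro and Ito
\cite{AI20}.

The second ingredient is a lattice for which this bound is strong enough, and for which the
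quotient of the torus is stably rational (Section~\ref{sec.Lattices}). We find it among the stably
free modules over a definite quaternion order. Such modules need not be free, as Swan
discovered \cite{Sw62}. There are so many of them that a count in the spirit of the
Minkowski--Hlawka theorem applies.

In Section~\ref{sec.Quotients} we show that the fibration $X \to Z$ and the affine coordinate ring of
its generic fibre are intrinsic to the field $\CC(X)$, and we deduce a formula for $\Bir(X)$. The idea
of controlling a fibre space through log canonical thresholds of its fibres comes from Pukhlikov
\cite{Pu05, Pu15}. Equivariant solidity of toric varieties was studied by Cheltsov, Dubouloz and
Kishimoto \cite{CDK23} and by Koll\'ar \cite{Ko22}. In contrast to these works, we treat all
birational maps of the quotient, and not only the equivariant maps of the cover.

The results above are proved in Section~\ref{sec.Proofs}. There the double cover is used to remove
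all symmetries of $Z$. Its involution exchanges two copies of the same torus, and for this reason it
does not change the stable birational class.

\section{Notation and preliminary results}
\label{sec.Prelim}

In this section $L$ is the function field of a variety. We identify the group of birational
transformations of the variety with $\Aut(L/\CC)$.

\subsection{Valuations and differential forms}
A \emph{divisorial valuation} $\nu \colon L^\ast \to \ZZ$ is the order of vanishing along a prime
divisor on a normal model of $L$. If $\eta$ is a non-zero rational pluricanonical form, then
$\nu(\eta)$ denotes its order of vanishing along that divisor.

Let $\OO_\nu$ be the valuation ring and $\varpi$ a uniformizer. Let $\Omega_\nu$ be the exterior
algebra of the free $\OO_\nu$-module generated by $\Omega_{\OO_\nu/\CC}$ and
$\dlog \varpi = d\varpi/\varpi$. For a non-zero rational differential form $\alpha$ we let
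$\lambda_\nu(\alpha)$ be the largest integer $j$ with $\alpha \in \varpi^j \Omega_\nu$. Then
\[
	\lambda_\nu(\alpha \wedge \beta) \geq \lambda_\nu(\alpha) + \lambda_\nu(\beta) \, , \qquad
	\lambda_\nu(\dlog f) \geq 0 \, , \qquad \lambda_\nu(df) \geq \nu(f) \, .
\]
For forms of top degree we have $\lambda_\nu(\alpha) = \nu(\alpha) + 1$. Accordingly, we put
$\lambda_\nu(\eta) = \nu(\eta) + k$ for a $k$-canonical form $\eta$. If $\tilde\nu$ is a divisorial
valuation of a finite extension of $L$ that lies over $\nu$ with ramification index $r$, then the
Riemann--Hurwitz formula reads
\begin{equation}
	\label{Eq.RH}
	\lambda_{\tilde\nu}(\eta) = r \, \lambda_\nu(\eta) \, .
\end{equation}

\subsection{Adjoint linear systems}
Let $V \subseteq L$ be a non-zero $\CC$-subspace of finite dimension, and put
$\nu(V) = \min \{ \nu(f) \mid f \in V \}$. For a rational number $t > 0$ and an integer $k \geq 1$
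with $kt \in \ZZ$, let $\cA_k(V, t)$ be the space of rational $k$-canonical forms $\eta$ such that
\begin{equation}
	\label{Eq.adjoint}
	\nu(\eta) \geq kt \, \nu(V) \qquad \textrm{for all divisorial valuations $\nu$ of $L$} \, .
\end{equation}
Suppose that $W$ is a projective model of $L$ with canonical singularities, and that $V$ is a base
point free subspace of $H^0(W, \OO(D))$ for a Cartier divisor $D$. Then, for divisible enough $k$,
\begin{equation}
	\label{Eq.geometric}
	\cA_k(V, t) = H^0(W, kK_W + ktD) \, .
\end{equation}

\begin{definition}
	We call $V$ \emph{good} if there is a smallest $t > 0$ such that $\cA_k(V, t) \neq 0$ for some
	$k$. In this case we denote it by $\tau(V)$, and we define:
	\begin{itemize}[left=0pt]
		\item $\cF(V) \subseteq L$ is the subfield generated by all quotients $\eta/\eta'$, where
		$k$ varies and $\eta, \eta' \in \cA_k(V, \tau(V))$ are non-zero;
		\item $\cD(V)$ is the set of divisorial valuations $\nu$ that are trivial on $\cF(V)$ and
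		give equality in~\eqref{Eq.adjoint} for all $k$ and all non-zero
		$\eta \in \cA_k(V, \tau(V))$.
	\end{itemize}
\end{definition}

We write $V^c$ for the span of the products of $c$ elements of $V$.

\begin{lemma}
	\label{Lem.invariance}
	Let $f \in L^\ast$, $c \geq 1$ and $\varphi \in \Aut(L/\CC)$. If one of the spaces $V$, $fV^c$,
	$\varphi(V)$ is good, then all of them are, and
	\[
		\cF(fV^c) = \cF(V), \quad \cD(fV^c) = \cD(V), \quad
		\cF(\varphi V) = \varphi \cF(V), \quad \cD(\varphi V) = \varphi \cD(V) \, .
	\]
\end{lemma}

\begin{proof}
	The definitions are intrinsic to $L$, which gives the statements about $\varphi$. Using
	powers of $\eta$ and the identity $\eta/\eta' = \eta \eta'^{\,j-1}/\eta'^{\,j}$, we may restrict
	$k$ to the multiples of any fixed integer. It remains to note that
	$\cA_k(fV^c, t) = f^{kt} \cA_k(V, ct)$.
\end{proof}

\subsection{Lattices and stable rationality}
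Let $G$ be a finite group. A \emph{$G$-lattice} is a $G$-module $M$ that is free of finite rank over
$\ZZ$. We write $M^\vee = \Hom(M, \ZZ)$, and $M_G$ for the coinvariants. For a field $K$, the Laurent
polynomial ring $K[M]$ has the basis $x^m$, $m \in M$, and $K(M)$ is its field of fractions.
The following number governs our construction:
\[
	\kappa_G(M) \coloneqq \min_{\substack{0 \neq u \in M \\ 0 \neq v \in M^\vee}} \
	\max_{g \in G} \, |\pair{gu}{v}| \, .
\]

A $G$-lattice $M$ is \emph{quasi-permutation} if there is an exact sequence
\begin{equation}
	\label{Eq.quasiperm}
	0 \to M \to P_1 \to P_2 \to 0 \, ,
\end{equation}
where $P_1$ and $P_2$ have $\ZZ$-bases that are permuted by $G$. This property is preserved by direct
sums, inflation and induction. We use three standard facts, for which we refer to
\cite{EM73, Le74, CS77} and \cite[Chapters~2 and~9]{Lo05}. Let $K' \supseteq \CC$ be a field with a
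faithful $\CC$-linear action of $G$.
\begin{enumerate}[label=(L\arabic*), left=0pt]
	\item \label{L1} If $M'$ and $M \oplus M'$ are quasi-permutation, then so is $M$.
	\item \label{L2} For a complex representation $U$ of $G$, the field $K'(U)^G$ is purely
	transcendental over $K'^G$ (the no-name lemma).
	\item \label{L3} Given~\eqref{Eq.quasiperm}, the fields $K'(M)^G(t_1, \ldots, t_{\rk P_2})$ and
	$K'^G(t_1, \ldots, t_{\rk P_1})$ are isomorphic over $K'^G$.
\end{enumerate}

\section{Orders of vanishing of Laurent polynomials}
\label{sec.Laurent}

This section contains the estimate that replaces the usual exclusion of maximal singularities.
Let $K$ be a finitely generated extension of $\CC$, and let $M$ be a lattice. A basis of $M$ gives
monomials $x_1, \ldots, x_N$ and the form
\[
	\omega = \dlog x_1 \wedge \cdots \wedge \dlog x_N \, ,
\]
which is independent of the basis up to sign. For a lattice polytope $\Delta \subseteq M_\RR$ we put
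\[
	\ell(\Delta) \coloneqq \max \{ t \geq 0 \mid
	tu \in \Delta - \Delta \ \textrm{for some} \ 0 \neq u \in M \} \, .
\]
A divisorial valuation $\nu$ of $K(M)$ defines a vector $v_\nu \in M^\vee$ by
$\pair{m}{v_\nu} = \nu(x^m)$. It also defines the Gauss valuation
\[
	w_\nu \Big( \sum c_m x^m \Big) \coloneqq \min_m \big( \nu(c_m) + \pair{m}{v_\nu} \big)
\]
on $K[M]$. Clearly $w_\nu \leq \nu$. We bound the difference from the other side:

\begin{proposition}
	\label{Prop.estimate}
	Let $b_1, \ldots, b_s$ be a transcendence basis of $K$ over $\CC$, and put
	$\Theta = \dlog b_1 \wedge \cdots \wedge \dlog b_s \wedge \omega$. If $0 \neq f \in K[M]$ has
	its support in $\Delta$, then
	\[
		\nu(f) \leq w_\nu(f) + \ell(\Delta) \, \lambda_\nu(\Theta)
	\]
	for every divisorial valuation $\nu$ of $K(M)$.
\end{proposition}

\begin{proof}
	Write $\ell = \ell(\Delta)$. If $\ell = 0$, then $f$ is a monomial and there is nothing to prove.
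	So assume $\ell > 0$.

	We first pass to positive characteristic. Choose a smooth affine model $B$ of $K$ on which the
	$b_i$ are \'etale coordinates, and on which the $b_i$ and the non-zero coefficients $c_m$ of $f$
	are units. Choose a smooth affine model $W$ of $K(M)$ on which $\nu$ is given by a smooth
	irreducible divisor $\{\varpi = 0\}$. After shrinking $W$ around the generic point of this
	divisor, we may assume the following. The set $\{\varpi \neq 0\}$ is open in
	$B \times \Spec \CC[M]$. Each of $f$, $c_m$, $x_i$ is a unit times a power of $\varpi$. The
	form $\Theta$ is a generator of the canonical sheaf times a power of $\varpi$. These data are
	defined over a finitely generated subring of $\CC$, and they keep all the listed properties
	after reduction at a general closed point. Thus we may replace $\CC$ by an algebraically closed
	field of characteristic $p > 0$, without changing any of the numbers in the statement. The
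	$b_i$ then form a separating transcendence basis of $K$.

	Let $\cC$ be the Cartier operator on the rational forms of top degree, see e.g.\
	\cite[\S1.3]{BK05}. It is additive, it satisfies $\cC(g^p \eta) = g \, \cC(\eta)$, and it
	preserves regularity on smooth varieties. Moreover, $\cC(\Theta) = \Theta$, and
	$\cC(b^\alpha x^m \Theta) = 0$ unless $(\alpha, m) \in \ZZ^s \times M$ is divisible by $p$.
	Let $q = p^e$. As the $b^\alpha$ span $K$ over $K^q$, we get
	\begin{equation}
		\label{Eq.Cartier1}
		\cC^e(c \, x^m \Theta) = 0 \qquad \textrm{for all $c \in K$ and $m \in M \setminus qM$} \, .
	\end{equation}
	If $\lambda_\nu(\eta) = j$, then $\eta$ is the product of $\varpi^{p \lfloor (j-1)/p \rfloor}$ and
	a form that is regular at $\nu$. Hence
	$\lambda_\nu(\cC \eta) \geq \lfloor (j-1)/p \rfloor + 1 \geq j/p$, and by iteration
	\begin{equation}
		\label{Eq.Cartier2}
		q \, \lambda_\nu(\cC^e \eta) \geq \lambda_\nu(\eta) \, .
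	\end{equation}

	Let $a$ be the largest integer with $a\ell < q$, and write $f^a = \sum C_m x^m$. The support of
	$f^a$ lies in $a\Delta$. By the definition of $\ell$, no two distinct points of it are congruent
	modulo $qM$. For every $m$ in this support, \eqref{Eq.Cartier1} therefore gives
	\[
		\cC^e \big( C_m^{q-1} x^{-m} f^a \, \Theta \big) = \cC^e(C_m^q \Theta) = C_m \Theta \, .
	\]
	We apply~\eqref{Eq.Cartier2} and rearrange the terms to obtain
	\[
		a \, \nu(f) \leq \nu(C_m) + \pair{m}{v_\nu} + (q-1) \lambda_\nu(\Theta) \, .
	\]
	The minimum of $\nu(C_m) + \pair{m}{v_\nu}$ is $w_\nu(f^a) = a \, w_\nu(f)$. Now divide by $a$.
	Since $(q-1)/a$ tends to $\ell$ for $e \to \infty$, the statement follows.
\end{proof}

\section{Stably free lattices with large pairings}
\label{sec.Lattices}

Here we construct the lattice on which all our examples are built.

Let $p \geq 11$ be a prime with $p \equiv 3 \bmod 4$, and let $\zeta$ be a primitive $p$-th root of
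unity. The field $F = \QQ(\zeta + \zeta^{-1})$ is totally real of odd degree $d = (p-1)/2$, and its
discriminant is $p^{d-1}$. Consider the totally definite quaternion algebra over $F$ and the order
\[
	D = \QQ(\zeta) \oplus \QQ(\zeta) j \, , \qquad \Lambda = \ZZ[\zeta] \oplus \ZZ[\zeta] j \, ,
	\qquad \textrm{where} \ j^2 = -1 \, , \ j \zeta = \zeta^{-1} j \, .
\]
The group $H = \langle -\zeta, j \rangle \subseteq \Lambda^\ast$ has order $4p$ and spans $\Lambda$
over $\ZZ$. By an \emph{ideal} we mean a non-zero left ideal of $\Lambda$. It is an $H$-lattice of
rank $4d$. An ideal $I$ is \emph{stably free} if $I \oplus \Lambda^r \simeq \Lambda^{r+1}$ for some
$r$.

\begin{theorem}
	\label{Thm.lattice}
	For every integer $C \geq 1$ and every large enough prime $p \equiv 3 \bmod 4$, there is an
	ideal $I$ that is a quasi-permutation $H$-lattice and satisfies $\kappa_H(I) > C$.
\end{theorem}

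The proof compares two counts. We need three lemmas.

\begin{lemma}
	\label{Lem.quasiperm}
	Every stably free ideal is a quasi-permutation $H$-lattice.
\end{lemma}

\begin{proof}
	By~\ref{L1} it suffices to treat $\Lambda$. This lattice is induced from the lattice
	$\ZZ[\zeta]$ of the cyclic group $\langle -\zeta \rangle = C_2 \times C_p$. The latter is
	isomorphic to the tensor product of the augmentation ideals of $\ZZ[C_2]$ and $\ZZ[C_p]$. Hence
	there is an exact sequence
	\[
		0 \to \ZZ[\zeta] \to \ZZ[C_2 \times C_p] \to \ZZ[C_2] \oplus \ZZ[C_p] \to \ZZ \to 0 \, ,
	\]
	whose last map is the difference of the augmentations. The invariant elements of $\ZZ[C_2]$
	and $\ZZ[C_p]$ map onto $2\ZZ$ and $p\ZZ$, so this map has an equivariant section. We obtain an
	exact sequence
	\[
		0 \to \ZZ[\zeta] \to \ZZ[C_2 \times C_p] \oplus \ZZ \to \ZZ[C_2] \oplus \ZZ[C_p] \to 0 \, ,
	\]
	and induction to $H$ finishes the proof.
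\end{proof}

\begin{lemma}
	\label{Lem.many}
	The order $\Lambda$ is maximal, and there are at least $p^{3(d-1)/2} (8\pi^2)^{-d}$ isomorphism
	classes of stably free ideals.
\end{lemma}

\begin{proof}
	The reduced discriminant of $\Lambda$ is generated by $(\zeta - \zeta^{-1})^2$, so it is the
	prime $\mathfrak{p}$ of $F$ above $p$. Thus $\mathfrak{p}$ is the only finite place at which $D$
	can ramify. The number of ramified places is even, and the $d$ real places are ramified. As $d$
	is odd, $D$ ramifies at $\mathfrak{p}$, and $\Lambda$ is maximal.

	Give the class of an ideal with right order $O$ the weight $1/[O^\ast : \OO_F^\ast] \leq 1$.
	Let $h$ and $h^+$ be the class number and the narrow class number of $F$. By Eichler's mass
	formula \cite[Main Theorem~26.1.5]{Vo21}, the total weight of all classes is
	\[
		\frac{2 \, \zeta_F(2)}{(2\pi)^{2d}} \, p^{3(d-1)/2} \, h \, (p-1) \, .
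	\]
	For a maximal order, the stably free classes carry exactly the fraction $1/h^+$ of the total
	weight, see \cite{Vi76} and \cite[\S3 and Theorem~5.11]{SV19}. The bound follows from
	$\zeta_F(2) > 1$ and $h^+ \leq 2^d h$.
\end{proof}

\begin{lemma}
	\label{Lem.few}
	There are at most $(2C+1)^{4p} (4pC^2)^{5d/4}$ isomorphism classes of ideals $I$ with
	$\kappa_H(I) \leq C$.
\end{lemma}

\begin{proof}
	The division algebra $D$ is a direct factor of $\QQ[H]$. Let $J$ be the intersection of this
	factor with $\ZZ[H]$. It is a $\Lambda$-lattice of rank $4d$ over $\ZZ$.

	Let $u \in I$ and $v \in I^\vee$ be non-zero with $|\pair{gu}{v}| \leq C$ for all $g \in H$.
	The map
	\[
		\psi \colon I \to \ZZ[H] \, , \qquad y \mapsto \sum_{g \in H} \pair{g^{-1} y}{v} \, g
	\]
	is $H$-equivariant and non-zero. As $I_\QQ = D$ is a simple module, $\psi$ is injective with
	image in $J$. Thus $I$ is isomorphic to a $\Lambda$-lattice between $\Lambda z$ and $J$, where
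	$z = \psi(u) \neq 0$ has coefficients in $[-C, C]$. There are at most $(2C+1)^{4p}$ such
	elements $z$. We fix one of them and count the intermediate lattices.

	Equip $\ZZ[H]$ with the standard Euclidean norm. The lattice $\Lambda z$ has a basis of $4d$
	vectors of the form $gz$ with $g \in H$, and each has length at most $C \sqrt{4p}$. The covolume
	of $J$ is at least $1$, because its Gram matrix is integral. Hadamard's inequality gives
	\[
		[J : \Lambda z] \leq (4pC^2)^{2d} \, .
	\]

	Let $\mathfrak{q}$ be a prime of $F$, of norm $q$. Then $q = p$ or $q \equiv \pm 1 \bmod p$, so
	$q \geq 10$. Since $\Lambda$ is maximal, every $\Lambda_\mathfrak{q}$-lattice in
	$D_\mathfrak{q}$ is free of rank one. Hence it has at most $q+1$ maximal sublattices, each of
	index $q^2$. Let $q^{2e}$ be the $\mathfrak{q}$-part of $[J : \Lambda z]$. The completion at
	$\mathfrak{q}$ of an intermediate lattice is reached from $J_\mathfrak{q}$ by passing at most $e$
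	times to a maximal sublattice. The number of possibilities is thus at most
	\[
		\sum_{i=0}^{e} (q+1)^i \leq (q+2)^e \leq q^{5e/4} \, .
	\]
	Multiplying over all $\mathfrak{q}$, we find at most
	$[J : \Lambda z]^{5/8} \leq (4pC^2)^{5d/4}$ intermediate lattices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm.lattice}]
	For fixed $C$, the logarithms of the bounds in Lemma~\ref{Lem.many} and Lemma~\ref{Lem.few} are
	$\frac{3}{2} d \log p + O(p)$ and $\frac{5}{4} d \log p + O(p)$, respectively. Hence, for large
	$p$, some stably free ideal $I$ has $\kappa_H(I) > C$. It is quasi-permutation by
	Lemma~\ref{Lem.quasiperm}.
\end{proof}

We record the remaining properties of $I$ that will be used.

\begin{lemma}
	\label{Lem.properties}
	Every ideal $I$ satisfies:
	\begin{enumerate}[left=0pt]
		\item $H$ contains $-\id_I$, and $g - 1$ is injective on $I$ for all $1 \neq g \in H$;
		\item $I_H = 0$;
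		\item $\OO_F^\ast$ has finite index in $\Aut_H(I)$, and an element of $\OO_F^\ast$ of
		infinite order has no eigenvalue on $I$ that is a root of unity.
	\end{enumerate}
\end{lemma}

\begin{proof}
	The first statement holds because $-1 \in H$ and $D$ is a division algebra. The second holds
	because $1 - (-\zeta)$ is a unit of $\ZZ[\zeta]$. The group $\Aut_H(I)$ is the unit group of the
	right order of $I$, which contains $\OO_F^\ast$ with finite index as $D$ is totally definite
	\cite[\S26.5]{Vo21}. Finally, the eigenvalues of an element of $\OO_F^\ast$ are its Galois
	conjugates.
\end{proof}

\section{\texorpdfstring{Birational transformations of the quotients $(T \times B)/G$}
{Birational transformations of the quotients}}
\label{sec.Quotients}

We now determine the birational transformations of a general class of quotients. Let $G$ be a finite
group and $M \neq 0$ a $G$-lattice. Let $B$ be a smooth projective variety with ample canonical class
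on which $G$ acts. We allow $B$ to be a point. Denote by $G_0$ the kernel of the action on $B$.

\begin{definition}
	The triple $(G, M, B)$ is \emph{admissible} if
	\begin{enumerate}[label=(A\arabic*), left=0pt]
		\item \label{A1} $\kappa_G(M) \geq 5$;
		\item \label{A2} $g - 1$ has rank at least $4$ on $M$ for all $1 \neq g \in G$;
		\item \label{A3} $G_0$ contains $-\id_M$, and $M_{G_0} = 0$;
		\item \label{A4} some $\varepsilon \in \GL(M)$ commutes with $G$ and has no eigenvalue that
		is a root of unity.
	\end{enumerate}
\end{definition}

For the whole section we fix an admissible triple. We put $T = \Spec \CC[M]$ and
$X = (T \times B)/G$, and we use the notation
\[
	\tK = \CC(B), \quad \tR = \tK[M], \quad \tL = \tK(M), \qquad
	K = \tK^G, \quad R = \tR^G, \quad L = \tL^G = \CC(X) \, .
\]
We view $G$ as a subgroup of $\GL(M) \times \Aut(B)$, which acts faithfully on $\tL$.

\begin{theorem}
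	\label{Thm.Bir}
	The natural homomorphism
	\[
		\Norm_{\GL(M) \times \Aut(B)}(G) \, / \, G \to \Bir(X)
	\]
	is an isomorphism.
\end{theorem}

The main step is the description of all adjoint systems on $X$ in
Proposition~\ref{Prop.adjoint}. A divisorial valuation $\nu$ of $\tL$ is \emph{horizontal} if it is
trivial on $\tK$, and \emph{vertical} otherwise. Each primitive $v \in M^\vee$ gives a horizontal
\emph{monomial valuation} $\sum c_m x^m \mapsto \min_{c_m \neq 0} \pair{m}{v}$. For any $\nu$ we denote
by $r(\nu)$ its ramification index over $L$, and we put
\[
	A(\nu) \coloneqq \lambda_\nu(\theta_0 \wedge \omega) \, ,
\]
where $\theta_0$ generates the canonical sheaf of $B$ at the centre of $\nu$. This is the log
discrepancy of $\nu$ with respect to the toric boundary. We have $A(\nu) \geq 0$, and $A(\nu) = 0$ for
monomial valuations.

\begin{lemma}
	\label{Lem.inertia}
	If $r(\nu) > 1$, then $A(\nu) \geq 2 r(\nu)$.
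\end{lemma}

\begin{proof}
	The inertia group of $\nu$ is cyclic of order $r = r(\nu)$. Let $g$ be a generator. There is a
	primitive $r$-th root of unity $\rho$ such that $g(y)/y \equiv \rho^{\nu(y)}$ modulo the maximal
	ideal of $\OO_\nu$, for all $y \in \tL^\ast$. Hence $x^m \equiv 1$ for all $m \in r(g-1)M$. For
	such $m$, the logarithm $\log x^m$ is defined in the maximal ideal of the completion of
	$\OO_\nu$. We extend $m \mapsto \log x^m$ to a $\CC$-linear map on $(g-1)M_\CC$. This map is
	$g$-equivariant.

	Let $e_1, \ldots, e_s$ be a basis of $(g-1)M_\CC$ with $g e_i = \rho^{a_i} e_i$ and
	$0 < a_i < r$. The eigenvalues occur in complex conjugate pairs, so $\sum a_i = rs/2$. The image
	$z_i$ of $e_i$ satisfies $g z_i = \rho^{a_i} z_i$ and $\nu(z_i) > 0$. Thus
	$\nu(z_i) \geq a_i$. Complete the $e_i$ to a basis of $M_\CC$ by elements
	$m_{s+1}, \ldots, m_N$ of $M$. Up to a non-zero constant,
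	\[
		\omega = dz_1 \wedge \cdots \wedge dz_s \wedge
		\dlog x^{m_{s+1}} \wedge \cdots \wedge \dlog x^{m_N} \, .
	\]
	As $\lambda_\nu(\theta_0) \geq 0$, we get $A(\nu) \geq \sum a_i = rs/2$. Finally, $s \geq 4$
	by~\ref{A2}.
\end{proof}

Let $\cD_0$ be the set of divisorial valuations of $L$ that lie below a prime divisor of
$\Spec \tR$. We call a subspace $V \subseteq L$ of finite dimension \emph{non-degenerate} if it is
not contained in $fK$ for any $f \in L$.

\begin{proposition}
	\label{Prop.adjoint}
	Every non-degenerate subspace $V \subseteq L$ is good and satisfies $\cF(V) = K$. The set
	$\cD(V)$ consists of $\cD_0$ and of finitely many valuations that lie below monomial
	valuations.
\end{proposition}

\begin{proof}
	As $\tR$ is factorial, we can write $V = f_0 V_0$, where $V_0 \subseteq \tR$ has no common
	factor. Every $g \in G$ multiplies $f_0$ by a unit of $\tR$. Hence the quotient of $V^{|G|}$ by
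	$\prod_{g} g(f_0) \in L$ lies in $R$ and has no common factor in $\tR$. It is non-degenerate,
	since $K$ is algebraically closed in $L$. By Lemma~\ref{Lem.invariance} we may thus assume that
	$V$ itself lies in $R$ and has no common factor in $\tR$.

	Let $\Delta$ be the convex hull of the supports of the elements of $V$. A general element of $V$
	has Newton polytope $\Delta$, and $\Delta \neq \{0\}$. For $\sum c_m x^m \in V$ and $g \in G$ we
	have $c_{gm} = g(c_m)$. In particular, $\Delta$ is $G$-invariant, and $c_{-m} = c_m$
	by~\ref{A3}. Put
	\[
		\ell = \ell(\Delta) > 0 \, , \qquad h(v) = \max_{m \in \Delta} \pair{m}{v} \, , \qquad
		\mu = \min_{0 \neq v \in M^\vee} h(v) \in \ZZ \, .
	\]
	As $\Delta - \Delta = 2\Delta$, there is a non-zero $u \in M$ with
	$\frac{\ell}{2} u \in \Delta$. Then $\pm \frac{\ell}{2} gu \in \Delta$ for all $g \in G$,
	and~\ref{A1} gives
	\begin{equation}
		\label{Eq.margin}
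		\mu \geq \tfrac{5}{2} \ell > 2\ell \, .
	\end{equation}
	In particular, the lattice polytope $\Delta$ lies in no hyperplane, and $h$ is a norm. So the set
	$\Sigma = \{ v \in M^\vee \mid h(v) = \mu \}$ is finite and consists of primitive vectors. It is
	$G$-invariant, hence symmetric, and it spans $M^\vee_\RR$ by~\ref{A1}.

	\begin{claim}
		\label{Claim1}
		Let $c$ be a non-zero coefficient of an element of $V$. Every divisorial valuation $\nu$ of
		$\tL$ satisfies
		\begin{equation}
			\label{Eq.key}
			\nu(V) \leq \nu(c) + \mu \big( A(\nu) - r(\nu) \big) \, .
		\end{equation}
		For horizontal $\nu$, equality holds if and only if $\nu$ is given by a prime divisor of
		$\Spec \tR$ or is the monomial valuation of some $v \in \Sigma$. In these two cases
		$r(\nu) = 1$.
	\end{claim}

	\begin{proof}
		We abbreviate $A = A(\nu)$, $r = r(\nu)$ and $v = v_\nu$. If $r > 1$, then
		Lemma~\ref{Lem.inertia} and~\eqref{Eq.margin} give
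		\begin{equation}
			\label{Eq.ramified}
			\ell A < \tfrac{1}{2} \mu A \leq \mu (A - r) \, .
		\end{equation}

		Let $\nu$ be vertical. Choose local coordinates $b_1, \ldots, b_s$ of $B$ at a general point
		of the centre of $\nu$, such that $b_1$ vanishes on the centre. The form $\Theta$ of
		Proposition~\ref{Prop.estimate} satisfies
		\[
			0 \leq \lambda_\nu(\Theta) = A - \sum_i \nu(b_i) \leq A - 1 \, .
		\]
		Let $f \in V$ have the coefficient $c$ at $x^m$. It has the same coefficient at $x^{-m}$,
		so $w_\nu(f) \leq \nu(c)$. Proposition~\ref{Prop.estimate} yields
		\[
			\nu(V) \leq \nu(f) \leq \nu(c) + \ell (A - 1) \, .
		\]
		This implies~\eqref{Eq.key}, by~\eqref{Eq.margin} if $r = 1$ and by~\eqref{Eq.ramified} if
		$r > 1$.

		Now let $\nu$ be horizontal. Then $\nu(c) = 0$, and $\lambda_\nu(\Theta) = A$ for every
		transcendence basis of $\tK$. We apply Proposition~\ref{Prop.estimate} to a general element
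		of $V$ and get
		\begin{equation}
			\label{Eq.horizontal}
			\nu(V) \leq - h(v) + \ell A \, .
		\end{equation}
		If $r > 1$, then \eqref{Eq.key} holds strictly by~\eqref{Eq.ramified}. By
		Lemma~\ref{Lem.inertia}, this case does not occur for prime divisors of $\Spec \tR$, where
		$A = 1$, or for monomial valuations, where $A = 0$. Assume from now on that $r = 1$.

		If $v \neq 0$, then \eqref{Eq.horizontal} gives $\nu(V) \leq -\mu + \mu A$, which
		is~\eqref{Eq.key}. Equality forces $v \in \Sigma$ and $A = 0$. But $A = 0$ implies
		$\nu = w_\nu$ on $\tR$, by Proposition~\ref{Prop.estimate}, so $\nu$ is monomial.
		Conversely, the monomial valuation of $v \in \Sigma$ has $\nu(V) = -\mu$ and gives equality.

		If $v = 0$, then $\nu$ has a centre on the smooth $\tK$-variety $\Spec \tR$, and $A$ is its
		usual log discrepancy. If the centre is a divisor, then $A = 1$ and $\nu(V) = 0$, because
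		$V$ has no common factor. So equality holds. Otherwise $A \geq 2$, and
		$\nu(V) \leq \ell A < \frac{1}{2} \mu A \leq \mu (A - 1)$.
	\end{proof}

	Fix a coefficient $c$ as in Claim~\ref{Claim1}, and put $\gamma = \prod_{g \in G} g(c) \in K$.
	Let $k$ be a positive multiple of $2 \mu |G|$, and let $\theta \in H^0(B, kK_B)^G$ be non-zero.
	The $k$-canonical form
	\[
		\eta_\theta = \gamma^{k/(\mu |G|)} \, \theta \, \omega^{k}
	\]
	is $G$-invariant. Hence it is a $k$-canonical form of $L$.

	\begin{claim}
		\label{Claim2}
		We have $\eta_\theta \in \cA_k(V, 1/\mu)$. A divisorial valuation of $L$ that is trivial on
		$K$ gives equality in~\eqref{Eq.adjoint} for $\eta_\theta$ if and only if the valuations
		above it give equality in~\eqref{Eq.key}.
	\end{claim}

	\begin{proof}
		Let $\nu$ be a divisorial valuation of $\tL$ above the valuation $\nu_0$ of $L$, and write
		$r = r(\nu)$. Every $g(c)$ is again a coefficient of an element of $V$, so we may
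		average~\eqref{Eq.key} over these coefficients. Using~\eqref{Eq.RH} and the regularity of
		$\theta$, we obtain
		\[
			r \big( \nu_0(\eta_\theta) + k \big) = \lambda_\nu(\eta_\theta)
			\geq \frac{k}{\mu |G|} \, \nu(\gamma) + k A(\nu)
			\geq \frac{k}{\mu} \, \nu(V) + kr
			= r \Big( \frac{k}{\mu} \, \nu_0(V) + k \Big) \, .
		\]
		If $\nu_0$ is trivial on $K$, then $\nu$ is horizontal. In this case the first inequality
		is an equality, and the second one is~\eqref{Eq.key}.
	\end{proof}

	\begin{claim}
		\label{Claim3}
		If $t < 1/\mu$, then $\cA_k(V, t) = 0$ for all $k$. The quotient of two non-zero elements of
		$\cA_k(V, 1/\mu)$ lies in $K$.
	\end{claim}

	\begin{proof}
		Let $t \leq 1/\mu$ and $0 \neq \eta \in \cA_k(V, t)$. Fix a non-zero rational top form
		$\theta_1$ on $B$, and write $\eta = y \, (\theta_1 \wedge \omega)^k$ with $y \in \tL$. We
		test~\eqref{Eq.adjoint} on the unramified valuations from Claim~\ref{Claim1}. The prime
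		divisors of $\Spec \tR$ show that $y \in \tR$. The monomial valuation of $v \in \Sigma$ shows
		that $\pair{m}{v} - k \geq -kt\mu$ for every $m$ in the support of $y$. Hence
		\[
			\pair{m}{v} \geq k(1 - t\mu) \geq 0 \qquad \textrm{for all $v \in \Sigma$} \, .
		\]
		As $\Sigma$ is symmetric and spans $M^\vee_\RR$, we get $m = 0$ and $t\mu = 1$. Thus
		$y \in \tK$, and the quotients in question lie in $\tK \cap L = K$.
	\end{proof}

	Since $K_B$ is ample, the spaces $H^0(B, kK_B)^G$ are non-zero for divisible enough $k$, and the
	quotients of their elements generate $K = \CC(B/G)$. So Claim~\ref{Claim2} and
	Claim~\ref{Claim3} show that $V$ is good, with $\tau(V) = 1/\mu$ and $\cF(V) = K$. By
	Claim~\ref{Claim3}, all non-zero elements of $\cA_k(V, 1/\mu)$ have the same order along a
	valuation that is trivial on $K$. The description of $\cD(V)$ now follows from
	Claim~\ref{Claim1} and Claim~\ref{Claim2}.
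\end{proof}

\begin{lemma}
	\label{Lem.ring}
	Every $\varphi \in \Aut(L/\CC)$ satisfies $\varphi(K) = K$ and $\varphi(R) = R$.
\end{lemma}

\begin{proof}
	Choose a subspace $V$ of finite dimension that contains $1$ and generates the field $L$. Then
	$V$ and $\varphi(V)$ are non-degenerate. Lemma~\ref{Lem.invariance} and
	Proposition~\ref{Prop.adjoint} give $\varphi(K) = \varphi \cF(V) = \cF(\varphi V) = K$.

	Consequently, $\varphi$ permutes the non-degenerate subspaces, and it preserves the intersection
	of the sets $\cD(V)$ over all of them. This intersection is $\cD_0$. Indeed, the element
	$\varepsilon$ from~\ref{A4} acts on $L$, preserves $K$ and $\cD_0$, and has no finite orbit on the
	valuations below monomial valuations. Since $\cD(V) \setminus \cD_0$ is a finite set of such
	valuations, already the sets $\cD(\varepsilon^i V) = \varepsilon^i \cD(V)$, $i \in \ZZ$,
	intersect in $\cD_0$.

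	As $\tR$ is normal, $R$ is the intersection of the valuation rings of the elements of $\cD_0$.
	Hence $\varphi(R) = R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm.Bir}]
	The homomorphism is injective by Galois theory. Let $\varphi \in \Aut(L/\CC)$, and let $\bK$ be
	an algebraic closure of $\tK$. By Lemma~\ref{Lem.ring}, $\varphi$ preserves $K$ and $R$. Extend
	$\varphi|_K$ to an automorphism $\sigma$ of $\bK$. Galois descent for $G/G_0 = \Gal(\tK/K)$ gives
	\[
		R \otimes_K \bK = \bK[M]^{G_0} \, ,
	\]
	and $\varphi \otimes \sigma$ is an automorphism of this ring.

	We first lift it to $\bK[M]$. By~\ref{A2}, the open subset $T^\circ \subseteq T_{\bK}$ on which
	$G_0$ acts freely has a complement of codimension at least two. By purity of the branch locus,
	$U = T^\circ/G_0$ is the smooth locus of $T_{\bK}/G_0$, and $T^\circ$ has the same \'etale
	fundamental group as $T_{\bK}$. Thus $\pi_1(U)$ is an extension of $G_0$ by
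	$\pi_1(T^\circ) \simeq M^\vee \otimes \widehat{\ZZ}$, on which $G_0$ acts faithfully. An element
	of $\pi_1(U)$ that centralizes an open subgroup of $\pi_1(T^\circ)$ must therefore lie in
	$\pi_1(T^\circ)$. So $\pi_1(T^\circ)$ is the largest open abelian subgroup of $\pi_1(U)$, and
	every automorphism of the scheme $U$ lifts to $T^\circ$. Hence $\varphi \otimes \sigma$ extends to
	an automorphism $\widetilde{\varphi}$ of $\OO(T^\circ) = \bK[M]$ that normalizes $G_0$.

	As $\widetilde{\varphi}$ preserves units, we have $\widetilde{\varphi}(x^m) = \chi(m) x^{a m}$ for
	some $a \in \GL(M)$ and some homomorphism $\chi \colon M \to \bK^\ast$. For $g \in G_0$ there is
	$g' \in G_0$ with $\widetilde{\varphi} g = g' \widetilde{\varphi}$. Evaluating both sides at $x^m$
	gives $\chi(gm) = \chi(m)$. Thus $\chi$ factors through $M_{G_0}$, and it is trivial
	by~\ref{A3}. This shows that $\widetilde{\varphi}$ is given by the pair $(a, \sigma)$.

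	The automorphisms of the ring $\bK[M]$ that fix $R$ pointwise form the group
	\[
		\cG = \{ (g, \delta) \in G \times \Gal(\bK/K) \mid g|_{\tK} = \delta|_{\tK} \} \, .
	\]
	Indeed, such an automorphism induces some $\delta \in \Gal(\bK/K)$. Up to an element of $\cG$ it
	then fixes $R \otimes_K \bK$, so it lies in $G_0$. Since $\widetilde{\varphi}$ preserves $R$, the
	pair $(a, \sigma)$ normalizes $\cG$. It thus normalizes the subgroup of pairs with $g = 1$, which
	is $\Gal(\bK/\tK)$. Hence $\sigma(\tK) = \tK$, and $(a, \sigma|_{\tK})$ normalizes
	$\cG/\Gal(\bK/\tK) = G$. As $K_B$ is ample, $\sigma|_{\tK}$ comes from an automorphism of $B$.
	So $\varphi$ is induced by an element of the normalizer.
\end{proof}

Proposition~\ref{Prop.adjoint} also controls the fibrations of $X$:

\begin{corollary}
	\label{Cor.fibrations}
	Let $X \dashrightarrow S$ be a dominant rational map.
	\begin{enumerate}[left=0pt]
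		\item If its general fibre is covered by rational curves, then $\CC(S) \subseteq K$.
		\item If it is birational to a Mori fibre space $\psi \colon W \to S$, then $\CC(S) = K$.
	\end{enumerate}
\end{corollary}

\begin{proof}
	(1): Suppose that $f \in \CC(S)$ does not lie in $K$. Then $V = \CC + \CC f$ is non-degenerate,
	hence good. Let $W$ be a smooth projective model of $X$ on which $f \colon W \to \PP^1$ is a
	morphism with fibre $D$. By~\eqref{Eq.geometric}, some multiple of $K_W + \tau(V) D$ is effective.
	By assumption, a very general point of $W$ lies on a rational curve $C$ with $D \cdot C = 0$. Such
	a curve is free \cite[Theorem~II.3.11]{Ko96}, so $K_W \cdot C < 0$. As $C$ is not contained in the
	effective divisor, this is a contradiction.

	(2): Choose an ample divisor $P$ on $S$ and an integer $e > 0$ such that
	$D = e(\psi^\ast P - K_W)$ is a very ample Cartier divisor. The space $V = H^0(W, \OO(D))$ is
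	non-degenerate, and by~\eqref{Eq.geometric}
	\[
		\cA_k(V, t) = H^0 \big( W, \, k(1 - te) K_W + kte \, \psi^\ast P \big)
	\]
	for divisible enough $k$. This vanishes for $t < 1/e$, since $-K_W$ is ample on the fibres. For
	$t = 1/e$ it equals $H^0(S, kP)$. Hence $\CC(S) = \cF(V) = K$.
\end{proof}

\section{Proofs of the main results}
\label{sec.Proofs}

For the rest of the article we fix $p$, $H$ and $I$ as in Theorem~\ref{Thm.lattice}, with
$\kappa_H(I) \geq 5$. An embedding $\QQ(\zeta) \subseteq \CC$ gives a faithful two-dimensional complex
representation $U_0$ of $H$. The surface $U_0/H$ is unirational, and hence rational.

\subsection{The case of a point}

\begin{proof}[Proof of Theorem~\ref{thm:solid}]
	By Lemma~\ref{Lem.properties}, the triple $(H, I, \textrm{point})$ is admissible. Put
	$X = \Spec \CC[I]^H$. The field $\CC(U_0)(I)^H$ is purely transcendental over $\CC(X)$
	by~\ref{L2}, and it is stably isomorphic to $\CC(U_0)^H$ by~\ref{L3}. So $X$ is stably rational.

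	In particular, $X$ is uniruled, and it is birational to a Mori fibre space \cite{BCHM10}. By
	Corollary~\ref{Cor.fibrations}, the base of every such Mori fibre space is a point. This gives the
	solid Fano variety $X_0$. By Theorem~\ref{Thm.Bir} we have
	$\Bir(X_0) \simeq \Norm_{\GL(I)}(H)/H$. The normalizer contains $\Aut_H(I)$ with finite index.
	By Lemma~\ref{Lem.properties} and Dirichlet's unit theorem, $\Bir(X_0)$ thus contains
	$\ZZ^{d-1}$ with finite index.
\end{proof}

\subsection{The general case}
We start by choosing a double cover without symmetries.

\begin{lemma}
	\label{Lem.cover}
	Every smooth projective variety $Z$ of positive dimension has a smooth double cover $B \to Z$
	such that $K_B$ is ample and the centralizer of the covering involution $\iota$ in $\Aut(B)$ is
	$\{ \id, \iota \}$.
\end{lemma}

\begin{proof}
	Let $a = h^0(Z, T_Z)$. Choose a very ample divisor $P$ such that $K_Z + P$ is ample and any
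	$2(a+1)$ distinct points impose independent conditions on $|2P|$. The automorphisms of $Z$ that
	preserve the linear system $|2P|$ form a linear algebraic group $Q$ of dimension at most $a$.

	Let $\id \neq \alpha \in Q$. We can choose points $z_0, \ldots, z_a$ such that the $z_i$ and the
	$\alpha(z_i)$ are pairwise distinct. On an eigenspace of a lift of $\alpha$ to $H^0(Z, 2P)$, the
	values at the $\alpha(z_i)$ are determined by the values at the $z_i$. So the fixed locus of
	$\alpha$ in $|2P|$ has codimension at least $a+1$. As $\dim Q \leq a$, a general $D \in |2P|$ has
	trivial stabilizer in $Q$. It is also smooth.

	Let $B$ be the double cover branched along $D$ that is defined by $P$. Then $K_B$ is the pull-back
	of $K_Z + P$, so it is ample. An automorphism of $B$ that commutes with $\iota$ induces an
	automorphism of $Z$ that preserves $D$, and the latter is the identity.
\end{proof}

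\begin{proof}[Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:rigid}]
	Put $M = I \oplus I$, $G_0 = H \times H$ and $G = G_0 \rtimes \ZZ/2\ZZ$, where the generator of
	$\ZZ/2\ZZ$ exchanges the two factors. Let $N_0 \subseteq \GL(M)$ be the group of elements that
	normalize both $G$ and $G_0$, and define
	\[
		\Gamma \coloneqq N_0/G_0 \, .
	\]
	The centralizer of $G$ in $\GL(M)$ has finite index in $N_0$, and it is the diagonal copy of
	$\Aut_H(I)$. Hence $\Gamma$ contains $\ZZ^{d-1}$ with finite index. The $G$-lattice $M$ is induced
	from the $G_0$-lattice $I$, so it is quasi-permutation. We fix a sequence~\eqref{Eq.quasiperm}
	for it, and we put $m = 4 + \rk P_2$ and $n = \rk M$. None of these data depend on $Z$.

	We may assume that $Z$ is smooth and projective. Let $B \to Z$ be as in Lemma~\ref{Lem.cover},
	and let $G$ act on $B$ through $G/G_0 = \langle \iota \rangle$. We take
	\[
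		\pi \colon X = (T \times B)/G \to B/G = Z \, .
	\]

	\begin{claim}
		The triple $(G, M, B)$ is admissible.
	\end{claim}

	\begin{proof}
		Let $u = (u_1, u_2) \in M$ and $v = (v_1, v_2) \in M^\vee$ be non-zero. Replacing $u$ and $v$
		by $G$-translates, we may assume $u_1 \neq 0$ and $v_1 \neq 0$. Choose $g \in H$ with
		$|\pair{g u_1}{v_1}| \geq 5$. For a suitable sign, $(g, \pm 1) \in G_0$ satisfies
		$|\pair{(g, \pm 1) u}{v}| \geq 5$. This is~\ref{A1}.

		By Lemma~\ref{Lem.properties}, a non-trivial element of $G_0$ has no fixed vector in one of
		the two summands. An element of $G \setminus G_0$ has no fixed vector in $I \oplus 0$. In
		both cases the rank of $g - 1$ is at least $\rk I = 4d$, which gives~\ref{A2}.
		Conditions~\ref{A3} and~\ref{A4} follow directly from Lemma~\ref{Lem.properties}.
	\end{proof}

	Theorem~\ref{thm:rigid} is now Corollary~\ref{Cor.fibrations}. Next we compute $\Bir(X)$. A pair
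	$(a, \beta) \in \GL(M) \times \Aut(B)$ normalizes $G$ if and only if $a \in N_0$ and $\beta$
	commutes with $\iota$. By the choice of $B$ and Theorem~\ref{Thm.Bir},
	\[
		\Bir(X) \simeq \big( N_0 \times \langle \iota \rangle \big) / G \simeq N_0/G_0 = \Gamma \, .
	\]

	It remains to determine the stable birational class of $X$. The group $G$ acts faithfully on
	$U = U_0 \oplus U_0$, and thus on $K' = \CC(U \times B)$. Since $U_0/H$ is rational,
	$(U \times B)/G$ is birational to $(\AA^2 \times \AA^2 \times B)/\langle \iota \rangle$, where
	$\iota$ exchanges the two planes. By~\ref{L2}, this quotient is birational to $Z \times \AA^4$.
	Again by~\ref{L2}, the field $K'(M)^G$ is the function field of $X \times \AA^4$. Now~\ref{L3}
	shows that $X \times \PP^{4 + \rk P_2}$ is birational to $Z \times \PP^{4 + \rk P_1}$. As
	$\rk P_1 = \rk P_2 + n$, this finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
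	By Theorem~\ref{thm:main}, every stable birational class contains a variety with group $\Gamma$,
	which gives the first statement. For the second, apply Theorem~\ref{thm:main} to $\PP^3$ and to
	the Artin--Mumford threefold, which is unirational and not stably rational \cite{AM72}.
\end{proof}

\end{document}
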